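\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\RSS}{\mathrm{RSS}}

\begin{document}

\begin{center}
{\Large\bf Sequential tilting for feature selection with ultra-high dimensional feature space and arbitrary design}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We introduce sequential tilting, a randomized procedure for selecting $k$ relevant features out of $p$ in a linear model. The design matrix and the set of relevant features are arbitrary. The nonzero coefficients are assumed to have a bounded density on their own unknown scales. For every $\eta\in(0,1]$ and every fixed confidence level, the procedure takes time $p^{2+\eta k}$, up to lower-order factors, and finds a model of size $(k\ln p)^{O(1/\eta)}$ with mean squared prediction error $\sigma^2(k\ln p)^{O(1/\eta)}/n$. Neither bound involves a coherence, a condition number or the signal-to-noise ratio. Under an identifiability condition alone, the procedure selects exactly the relevant features. For fixed $k$, polylogarithmically many observations and nearly quadratic time therefore suffice, where exhaustive search takes time $p^k$.
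\end{abstract}

\section{Introduction}

In genetic mapping and many similar studies, a response depends on a few of $p$ candidate features, and $p$ may be exponential in a power of the sample size $n$. The features are often strongly dependent, in ways that the investigator neither controls nor can check. The task is to identify the $k$ relevant features without examining all of the roughly $p^k$ possible models.

Penalized methods such as the Lasso \cite{Tib} avoid the search at the price of conditions on the design, for instance the irrepresentable condition \cite{ZY} or the restricted eigenvalue condition \cite{BRT}. Sequential methods pay a similar price. Orthogonal matching pursuit is analyzed under an exact recovery condition \cite{Tropp}, and forward regression under bounded eigenvalues \cite{Wang}. Luo and Chen \cite{LC}, whose paper is our starting point, proposed the sequential Lasso and proved it selection consistent when $\ln p=O(n^\kappa)$. They require that, at every stage, some relevant feature be more correlated with the residual signal than all the irrelevant ones.

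Exhaustive search needs no condition of this kind. With the extended BIC, it is selection consistent provided essentially that no small model omitting a relevant feature reproduces the signal \cite{CC,LC2}. It is natural to ask whether such an identifiability condition is also enough for a fast procedure.

When the design and the coefficients are both chosen adversarially, there is much evidence that it is not \cite{FKT,GV,ZWJ}. Positive results for unrestricted designs are scarce. Kelner, Koehler, Meka and Rohatgi \cite{KKMR} treat covariance matrices with few outlying eigenvalues. For arbitrary covariance they save a polynomial factor over exhaustive search, but the exponent still grows linearly in $k$. Chandrasekaran, Meka and Stavropoulos \cite{CMS} achieve small prediction error in polynomial time for every design, provided the relevant set is uniformly random. Cand\`es and Plan \cite{CP} use random signs, but together with a random relevant set and a coherence bound. A uniformly random set typically misses any small group of nearly collinear features, and such groups are a main source of difficulty.

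In this article both the design and the relevant set are arbitrary, and only the values of the nonzero coefficients are random. They may, for example, be independent and uniform on $[1,2]$, or normal with unequal unknown variances. We show that $(k\ln p)^{O(1/\eta)}$ observations and time $p^{2+\eta k}$ suffice for exact selection under an identifiability condition. The result reaches the ultra-high dimensional regime $\ln p=n^\kappa$ for small $\kappa$. For fixed $k$, the exponent of the running time can be taken arbitrarily close to $2$. Without noise, the result applies to every matrix in general position, however ill conditioned. We know of no published procedure that, for every design and every relevant set, succeeds with a number of observations polylogarithmic in $p$ and a time exponent independent of $k$.

The procedure keeps a probability distribution on the features in place of an active set. In each round it whitens the design with respect to this distribution and draws a feature that is correlated with the whitened response. The feature drawn is not declared relevant. It is used only to tilt the distribution towards the features that resemble it. The proof compares the procedure with a guide that knows the relevant set but never sees the response, and shows that the procedure copies the guide with probability at least $p^{-\eta k}$.

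Several ingredients come from elsewhere. The whitening is a ridge version of Forster's transform \cite{Forster}, computed by leverage reweighting in the spirit of \cite{CLM}. The passage from a ridge fit to a small model uses an identity from \cite{DKM}. The link between high rank, growth of moments and clustering appears in \cite{ABS,BBH}, and reweighting by powers of linear forms appears in \cite{BKS}. Trading success probability against the shrinkage of a candidate set is familiar from data-dependent hashing \cite{AR}.

The procedure and its basic properties are presented in \S\ref{sec2}. Selection consistency is proved in \S\ref{sec3}, which ends with special cases and the limits of the result.

\section{Procedure of sequential tilting and its basic properties}
\label{sec2}

Consider the model
\begin{equation}\label{model}
y=\mu+\epsilon,\qquad \mu=X\beta=\sum_{j\in s_0}\beta_jX_j ,
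\end{equation}
where $X$ is an $n\times p$ matrix with nonzero columns $X_1,\dots,X_p$, $p\ge 8$, and $s_0$ is a nonempty subset of $S=\{1,\dots,p\}$. The error $\epsilon\sim N(0,\sigma_0^2I)$ is independent of $\beta$, and $\sigma_0=0$ is allowed. Upper bounds $k\ge|s_0|$ and $\sigma\ge\sigma_0$, with $\sigma>0$, are given. Until the end of \S\ref{sec31}, the columns are rescaled to have Euclidean norm $\|X_i\|=1$.

For $s\subset S$, let $X(s)$ be the submatrix with columns in $s$, and let $H(s)$ be the projection onto its column space. Write
\[
\RSS(s)=\|[I-H(s)]y\|^2,\qquad \Delta(s)=\|[I-H(s)]\mu\|^2,\qquad L=\ln p .
\]
The procedure has tuning parameters $\eta\in(0,1]$ and $\delta\in(0,1/2]$. It also uses two bounds $A\ge1$ and $R\ge2$, whose meaning is given in \S\ref{sec31}. Put
\begin{equation}\label{constants}
\begin{gathered}
\Gamma=\{160(A+1)/\delta^3\}^{8/\eta},\qquad m=\lceil\log_2(kL)\rceil,\qquad q_h=2^{h+1},\\
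M=2(k+1)^7(4\Gamma)^{2m+2},\qquad \lambda=25\sigma^2ML .
\end{gathered}
\end{equation}
Note that $2kL\le q_m\le4kL$.

A \emph{state} is a probability vector $\nu$ on $S$ with positive entries. A \emph{run} starts from the uniform state and consists of $\lfloor kL\rfloor+1$ rounds. Each round has four steps.

\begin{itemize}
\item \textbf{Whitening.} For weights $v_i>0$ write
\[
\Omega=I+\sum_iv_iX_iX_i^\top,\qquad l_i=v_iX_i^\top\Omega^{-1}X_i .
\]
Start with $v_i=\nu_i$. As long as some $i$ has both $v_i<MR^2$ and $l_i<M\nu_i/2$, double $v_i$ for the smallest such $i$. When this stops, set
\[
B=\Omega^{-1/2},\qquad d_i=(M\nu_i/v_i)^{1/2},\qquad z_i=BX_i/d_i .
\]

\item \textbf{Drawing a candidate.} Draw $s\subset S$ with probability proportional to
\[
\det[X(s)^\top X(s)]\prod_{i\in s}v_i ,
\]
the empty set having weight $1$. Keep $s$ as a candidate if $|s|\le4M$.

\item \textbf{Scaling.} Set $a_0(i)=1$ and $b_0(w)=M^{-1/2}$ for all $i,w\in S$. For $h=0,\dots,m-1$, define in turn the seminorm
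\[
N_h(x)=\Big\{\sum_w\nu_w\Big|\frac{z_w^\top x}{b_h(w)}\Big|^{2q_h}\Big\}^{1/(2q_h)}
\]
on $\mathbb R^n$ and the numbers
\begin{align*}
a_{h+1}(i)&=\max\{a_h(i),\,N_h(z_i)\},\\
b_{h+1}(w)&=\max\Big\{b_h(w),\ \Big(\sum_i\nu_i\Big|\frac{z_w^\top z_i}{a_{h+1}(i)}\Big|^{q_{h+1}}\Big)^{1/q_{h+1}}\Big\}.
\end{align*}

\item \textbf{Tilting.} Choose each pair $(h,r)$ with $0\le r\le h<m$ with probability $1/\{2q_h(h+1)\}$. These probabilities sum to less than $1/2$. If $(h,r)$ is chosen, draw a pivot $w\in S$ with probability
\begin{equation}\label{Q}
Q_h(w)=\nu_w\Big|\frac{z_w^\top By}{b_h(w)N_h(By)}\Big|^{2q_h}
\end{equation}
(from $\nu$ if $N_h(By)=0$), and define a probability vector $\nu'$ by
\[
\nu'_i\propto\nu_i\,|z_w^\top z_i/a_r(i)|^{q_r}.
\]
This is the \emph{pivot move} $(h,r,w)$. If no pair is chosen, make the \emph{blind move}, for which $\nu_i'\propto\nu_i\,b_m(i)^2$. In either case the next state is $(k\nu+\nu')/(k+1)$.
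\end{itemize}

The procedure makes $\lceil 2p^{\eta k}\ln(1/\delta)\rceil$ independent runs. Among all the candidates and the empty set, let $s_*$ have the smallest $\RSS$. The selected set is
\[
\hat s=\{j\in s_*:\ \RSS(s_*\setminus\{j\})-\RSS(s_*)>\lambda\}.
\]

Within a run the response enters only through the probabilities (\ref{Q}). The state, and with it $B$, $z_i$, $a_h$ and $b_h$, is a deterministic function of $X$ and the moves made so far. The following three propositions hold in every state.

\begin{proposition}\label{p1}
The whitening step stops after at most $\sum_i\{1+\log_2(MR^2/\nu_i)\}$ doublings. Its output satisfies $\|B\|\le1$, $\sum_il_i\le M$ and
\[
\sum_i\nu_iz_iz_i^\top\preceq I/M .
\]
Moreover $\|z_i\|\le1$ for all $i$, and $\|z_i\|^2\ge1/2$ whenever $d_i>1/R$.
\end{proposition}

\begin{proof}
A weight is doubled only while it is below $MR^2$, which gives the count. Also $\|B\|\le1$ since $\Omega\succeq I$. Initially $l_i\le v_i\le M\nu_i$. Doubling $v_i$ increases $\Omega$, so it at most doubles $l_i$ and does not increase any other $l_j$. Hence $l_i\le M\nu_i$ for all $i$ throughout. This gives $\sum_il_i\le M$ and $\|z_i\|^2=l_i/(M\nu_i)\le1$. If $d_i>1/R$ then $v_i<MR^2$, and the stopping rule gives $l_i\ge M\nu_i/2$. Finally,
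\[
\sum_i\nu_iz_iz_i^\top=M^{-1}B(\Omega-I)B=M^{-1}(I-\Omega^{-1})\preceq I/M. \qedhere
\]
\end{proof}

\begin{proposition}\label{p2}
The set $s$ drawn in the second step satisfies $E|s|\le M$ and $E\|[I-H(s)]x\|^2=\|Bx\|^2$ for every fixed $x\in\mathbb R^n$.
\end{proposition}

\begin{proof}
These facts are known \cite{DKM}, and we recall the short argument. Let $\pi(s)=\det[X(s)^\top X(s)]\prod_{i\in s}v_i$. By the Cauchy--Binet formula, $\sum_s\pi(s)=\det\Omega$. Differentiating with respect to $\ln v_i$ gives $P(i\in s)=l_i$, so $E|s|\le M$. Now append $x$ as a further column with weight $1$. The same formula gives
\[
\det(\Omega+xx^\top)-\det\Omega=\sum_s\pi(s)\|[I-H(s)]x\|^2,
\]
and the left side equals $(x^\top\Omega^{-1}x)\det\Omega$.
\end{proof}

\begin{proposition}\label{p3}
The scaling step has the following properties.
\begin{enumerate}
\item[(i)] $\sum_i\nu_i|z_w^\top z_i/a_r(i)|^{q_r}\le b_r(w)^{q_r}$ for all $w$ and $0\le r\le m$.
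\item[(ii)] $a_m(i)\,b_m(i)\ge\nu_i^{1/q_m}\|z_i\|^2$ for all $i$.
\item[(iii)] $\sum_w\nu_w\,b_m(w)^2\le2/M$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $r=0$, (i) follows from Proposition \ref{p1}. For $r\ge1$ it holds by definition. Keeping only the term $i=w$ in (i), with $r=m$, gives (ii).

For (iii), let $q=q_{h+1}=2q_h$. Bound the maximum in the definition of $b_{h+1}(w)^q$ by a sum, and exchange the order of summation:
\[
\sum_w\nu_w\Big(\frac{b_{h+1}(w)}{b_h(w)}\Big)^{q}
\le1+\sum_i\nu_i\Big(\frac{N_h(z_i)}{a_{h+1}(i)}\Big)^{q}\le2 .
\]
Since $\sum_{h<m}1/q_{h+1}<1/2$, H\"older's inequality yields
\[
\Big\|\frac{b_m}{b_0}\Big\|_{L^2(\nu)}\le\prod_{h<m}\Big\|\frac{b_{h+1}}{b_h}\Big\|_{L^{q_{h+1}}(\nu)}\le\sqrt2 . \qedhere
\]
\end{proof}

Parts (ii) and (iii) explain why no condition on the design is needed. The product $a_m(i)b_m(i)$ is bounded below, whereas $b_m$ is typically of order $M^{-1/2}$. If $b_m(i)$ is unusually large, the blind move favors $i$. Otherwise $a_h(i)$ climbs from $1$ to a power of $M$ in only $m$ steps, so it jumps by a large factor at some step. We shall see that a jump makes a pivot move profitable.

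It remains to count operations, which we do in real arithmetic. In every round $\nu_i\ge p^{-1}(1+1/k)^{-kL}\ge p^{-2}$. Whitening therefore takes $O(p\ln(MRp))$ doublings, and each is a rank-one update costing $O(pn+n^2)$. Scaling and tilting need only the $p^2$ numbers $z_w^\top z_i$ and the $p$ numbers $z_w^\top By$, all of which are computed from $\Omega^{-1}$. The candidate is a sample from a determinantal point process of rank at most $n$, and can be drawn in time $p\cdot\mathrm{poly}(n)$ \cite{KT}. The whole procedure thus takes time
\begin{equation}\label{time}
p^{2+\eta k}\cdot\mathrm{poly}(n,k,\ln p,\ln M,\ln R),
\end{equation}
where the polynomial is absolute.

\section{Selection consistency of sequential tilting with ultra-high dimensional feature space}
\label{sec3}

A deterministic feature matrix is treated in \S\ref{sec31} and a random one in \S\ref{sec32}. Special cases follow in \S\ref{sec33}, and the limits of the result in \S\ref{sec34}.

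\subsection{The case of deterministic feature matrix}
\label{sec31}

Write $\beta_j=\tau_j\xi_j$ for $j\in s_0$, where the scales $\tau_j>0$ are deterministic and unknown. We make the following assumptions.
\begin{description}
\item[A1] Given the other components of $\xi$, each $\xi_j$ has a density bounded by $1$. Also $E\|\xi\|_\infty\le A$.
\item[A2] $\max_{j\in s_0}\tau_j\|X_j\|\le R\sigma$.
\end{description}
Independent coefficients uniform on $[\tau_j,2\tau_j]$ satisfy A1 with $A=2$. Independent $N(0,\tau_j^2)$ coefficients satisfy it with $A=\sqrt{2\ln(2k)}$. Assumption A2 only names an upper bound on the signal-to-noise ratio, and this bound affects nothing but the term $\ln R$ in (\ref{time}). Identifiability is measured, as in \cite{CC,LC2}, by
\[
\Delta_K=\min\{\Delta(s):\ |s|\le K,\ s_0\not\subset s\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $X$ and $s_0$ in (\ref{model}) be arbitrary, and suppose that A1 and A2 hold. Put $\Lambda=9(A/\delta)^2k^3\lambda$. With probability at least $1-4\delta$ over $\beta$, $\epsilon$ and the randomization of the procedure, both of the following hold.
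\begin{enumerate}
\item[(i)] $|s_*|\le4M$ and $\|H(s_*)y-\mu\|^2\le\Lambda$.
\item[(ii)] If $\Delta_{4M}>\Lambda$, then $\hat s=s_0$.
\end{enumerate}
The running time is (\ref{time}), and for an absolute constant $C$,
\begin{equation}\label{size}
\max\{4M,\ \Lambda/\sigma^2\}\le(k\ln p)^{C\ln(A/\delta)/\eta}.
\end{equation}
\end{theorem}

The proof rests on two lemmas. For a state $\nu$ put
\[
c_j=\tau_jd_j\quad(j\in s_0),\qquad c=\max_{j\in s_0}c_j,\qquad \Phi(\nu)=\sum_{j\in s_0}\ln(1/\nu_j),
\]
so that
\begin{equation}\label{Bmu}
B\mu=\sum_{j\in s_0}\xi_jc_jz_j .
\end{equation}
Call the state \emph{final} if $c\le c_*$, where $c_*=\sigma\sqrt{q_mM}$. In a final state $B\mu$ is small, and Proposition \ref{p2} provides a good candidate. We have to show that a run reaches a final state often enough.

\medskip\noindent\textbf{The guide.} We define a random sequence of moves which depends on $X$, $s_0$ and the $\tau_j$, but not on $\xi$ or $\epsilon$. It starts from the uniform state and stops at the first final state. In any other state, set
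\[
g(w)=\sum_{j\in s_0}c_j|z_w^\top z_j|,\qquad
G_h=\Big\{\sum_w\nu_w\Big(\frac{g(w)}{b_h(w)}\Big)^{2q_h}\Big\}^{1/(2q_h)},
\]
and define increasing thresholds by
\[
\theta_0=c,\qquad\theta_1=4k^2\Gamma(k+1)^{1/q_0}\theta_0,\qquad
\theta_{r+1}=4\Gamma(k+1)^{1/q_r}\theta_r\quad(1\le r<m).
\]

\emph{Case 1: $G_h\le\theta_{h+1}$ for all $h<m$.} The guide makes the blind move. We attach to this move the numbers $q=2$ and $t=1$.

\emph{Case 2: otherwise.} Let $h$ be the first index with $G_h>\theta_{h+1}$, and put $q=q_h$. The guide draws $w$ from the set $\{w:g(w)\ge b_h(w)G_h/2\}$, with probability $P_h(w)$ proportional to $\nu_w\{g(w)/b_h(w)\}^{2q}$. The complement of this set contributes at most $(G_h/2)^{2q}$ to $G_h^{2q}$, so
\begin{equation}\label{P}
P_h(w)\le2\nu_w\Big(\frac{g(w)}{b_h(w)G_h}\Big)^{2q}.
\end{equation}
Arrange the numbers $c_j|z_w^\top z_j|$, $j\in s_0$, as $e_1\ge e_2\ge\cdots$. Let $t$ be the smallest index maximizing $t^2e_t$. Since $\sum_i i^{-2}<2$,
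\begin{equation}\label{t}
g(w)\le2t^2e_t\le2t^2e_1 .
\end{equation}
The guide makes the pivot move $(h,r,w)$ with $r=\max\{0,\,h-\lceil\log_4t\rceil\}$.

\begin{lemma}\label{guide}
Every path of the guide reaches a final state within $kL$ moves, and satisfies
\[
\sum_{\rm moves}2q\sqrt t\ \le\ D,\qquad\text{where } D=\frac{8kL}{\ln\Gamma}.
\]
\end{lemma}

\begin{proof}
Initially $\Phi\le kL$, and always $\Phi\ge0$. We show that a move from a non-final state with $\Phi\le kL$ lowers $\Phi$ by at least $q\sqrt t\,\ln\Gamma/4$. This quantity exceeds $1$, so both claims follow.

We have $c_jN_r(z_j)\le G_r$ for $j\in s_0$, and hence $c_ja_{r+1}(j)\le\max\{c_ja_r(j),G_r\}$. By induction,
\begin{equation}\label{ca}
c_ja_r(j)\le\theta_r\qquad(j\in s_0)
\end{equation}
for all $r\le m$ in Case 1, and for all $r\le h$ in Case 2.

In Case 1, take $j$ with $c_j=c$. Since $c>c_*\ge\sigma$, A2 gives $d_j>1/R$, and so $\|z_j\|^2\ge1/2$. Since $\Phi\le kL\le q_m/2$, we have $\nu_j^{1/q_m}\ge e^{-1/2}$. Proposition \ref{p3}(ii) now gives $a_m(j)b_m(j)\ge1/4$. By (\ref{ca}) and $\sum_r1/q_r\le1$,
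\[
a_m(j)\le\theta_m/c\le(k+1)^3(4\Gamma)^m .
\]
Therefore, by Proposition \ref{p3}(iii),
\[
\frac{\nu_j'}{\nu_j}\ge\frac{M\,b_m(j)^2}{2}\ge\frac{M}{32(k+1)^6(4\Gamma)^{2m}}=(k+1)\Gamma^{2}.
\]

In Case 2, we first check that
\begin{equation}\label{gap}
\theta_{h+1}/\theta_r\ge4t^2\Gamma(k+1)^{1/q_r}.
\end{equation}
If $r=0$, this follows from $\theta_{h+1}\ge\theta_1$ and $t\le k$. If $r>0$, it follows from $\theta_{h+1}/\theta_{r+1}\ge16^{h-r}\ge t^2$. Let $j$ be one of the $t$ features corresponding to $e_1,\dots,e_t$. By (\ref{t}), the choice of $w$, and $b_r\le b_h$,
\[
c_j|z_w^\top z_j|\ge\frac{g(w)}{2t^2}\ge\frac{b_h(w)G_h}{4t^2}\ge\frac{b_r(w)\theta_{h+1}}{4t^2}.
\]
Proposition \ref{p3}(i), (\ref{ca}) and (\ref{gap}) then give
\[
\frac{\nu_j'}{\nu_j}\ge\Big(\frac{|z_w^\top z_j|}{a_r(j)b_r(w)}\Big)^{q_r}
\ge\Big(\frac{\theta_{h+1}}{4t^2\theta_r}\Big)^{q_r}\ge(k+1)\Gamma^{q_r}.
\]

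Set $r=0$ in Case 1. In both cases, passing to the state $(k\nu+\nu')/(k+1)$ multiplies the probabilities of $t$ relevant features by at least $\Gamma^{q_r}$, where $q_r\ge q/(2\sqrt t)$. It multiplies every other probability by at least $k/(k+1)$. Hence $\Phi$ falls by at least
\[
tq_r\ln\Gamma-k\ln(1+1/k)\ \ge\ \tfrac12tq_r\ln\Gamma\ \ge\ \tfrac14q\sqrt t\,\ln\Gamma. \qedhere
\]
\end{proof}

The states of an actual run depend on $\xi$, so A1 cannot be applied to them. The states of the guide do not depend on $\xi$. The next lemma exploits this through a change of measure.

\begin{lemma}\label{follow}
With probability at least $1-\delta$ over $(\xi,\epsilon)$, the conditional probability that a run visits a final state is at least $p^{-\eta k}$.
\end{lemma}

\begin{proof}
Fix a complete path $\omega$ of the guide. Let $P(\omega)>0$ be its probability under the guide. Let $Q(\omega)$ be the probability, given $(\xi,\epsilon)$, that a run begins with the moves of $\omega$. For a blind move of $\omega$ set $U=1$, and for a pivot move $(h,r,w)$ set
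\[
U=\frac{N_h(By)}{G_h}\cdot\frac{e_1}{|z_w^\top By|}.
\]

\emph{A moment bound for $U$.} With $\omega$ fixed, everything in $U$ except $y$ is deterministic. By (\ref{Bmu}) we have $|z_i^\top B\mu|\le\|\xi\|_\infty\,g(i)$ for all $i$, so
\[
N_h(By)\le\|\xi\|_\infty G_h+N_h(B\epsilon).
\]
Each $z_i^\top B\epsilon$ is centered normal with variance at most $\sigma^2$, and $b_h\ge M^{-1/2}$. Thus
\[
EN_h(B\epsilon)\le\{EN_h(B\epsilon)^{2q}\}^{1/(2q)}\le\sigma\sqrt{2qM}\le c_*<G_h ,
\]
and $E\{N_h(By)/G_h\}\le A+1$.

Next, let $j$ be the feature corresponding to $e_1$. Then $z_w^\top By/e_1$ equals $\pm\xi_j$ plus a function of $\epsilon$ and the other components of $\xi$. By A1 it has a density bounded by $1$. In particular $0<U<\infty$ almost surely, and
\[
E\Big(\frac{e_1}{|z_w^\top By|}\Big)^{1/2}\le\int_{-1/2}^{1/2}|u|^{-1/2}\,du=2\sqrt2 .
\]
H\"older's inequality with exponents $3$ and $3/2$ gives
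\begin{equation}\label{U}
EU^{1/3}\le2(A+1)^{1/3}.
\end{equation}

\emph{The likelihood ratio of one move.} A run makes the pivot move $(h,r,w)$ with probability $Q_h(w)/\{2q(h+1)\}\ge Q_h(w)/(2q^2)$. By (\ref{Q}), (\ref{P}) and (\ref{t}), the ratio of this probability to $P_h(w)$ is at least
\[
\frac1{4q^2}\Big(\frac{|z_w^\top By|\,G_h}{g(w)\,N_h(By)}\Big)^{2q}
\ge\frac{(2t^2U)^{-2q}}{4q^2}\ge(4t^2U)^{-2q}\ge20^{-2q\sqrt t}\,U^{-2q}.
\]
Here we used $2q\le2^q$ and $4t^2\le20^{\sqrt t}$. The final bound also holds for a blind move, which a run makes with probability greater than $1/2$.

\emph{The likelihood ratio of a path.} By Lemma \ref{guide}, the weights $2q/D$ of the moves of $\omega$ sum to at most $1$. Define
\[
V(\omega)=\sum_{\rm moves}\frac{2q}{D}\,U^{1/3}+\Big(1-\sum_{\rm moves}\frac{2q}{D}\Big).
\]
The inequality between weighted geometric and arithmetic means gives $\prod U^{2q}\le V(\omega)^{3D}$. Using Lemma \ref{guide} again,
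\[
Q(\omega)\ge P(\omega)\,20^{-D}\,V(\omega)^{-3D}.
\]

The guide has finitely many paths, and their probabilities do not depend on $(\xi,\epsilon)$. Hence, by (\ref{U}), the average $\bar V=\sum_\omega P(\omega)V(\omega)$ has expectation at most $2(A+1)^{1/3}$. By Markov's inequality, $\bar V\le2(A+1)^{1/3}/\delta$ with probability at least $1-\delta$.

No complete path is an initial segment of another, because the guide stops at the first final state. The probability that a run visits a final state is therefore at least $\sum_\omega Q(\omega)$. On the event just described, Jensen's inequality and (\ref{constants}) give
\[
\sum_\omega Q(\omega)\ge20^{-D}\,\bar V^{-3D}\ge\{160(A+1)/\delta^3\}^{-D}=\Gamma^{-\eta D/8}=p^{-\eta k}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
With probability at least $1-2\delta$, the conclusion of Lemma \ref{follow} holds and $\|\xi\|_\infty\le A/\delta$. Condition on such $(\xi,\epsilon)$. In a final state, (\ref{Bmu}) gives
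\[
\|B\mu\|\le k(A/\delta)c_*\le2(A/\delta)k^{3/2}\sigma\sqrt{ML}.
\]
By Proposition \ref{p2} and Markov's inequality, with probability at least $1/2$ the set $s^\circ$ drawn in the first final state of a run satisfies
\begin{equation}\label{good}
|s^\circ|\le4M,\qquad \Delta(s^\circ)^{1/2}\le2\|B\mu\|\le(A/\delta)k^{3/2}\sqrt\lambda .
\end{equation}
Each run thus produces a candidate satisfying (\ref{good}) with probability at least $p^{-\eta k}/2$. The probability that no run does so is at most $\delta$.

We next control the noise. For $|s|\le4M$, let $\Pi_s$ be the projection onto the span of $X(s)$ and $\mu$. It has rank at most $5M$ and is independent of $\epsilon$. There are at most $(p+1)^{4M}\le p^{5M}$ such sets. We use the bound $P(\chi^2_d>2d+3x)\le e^{-x}$ from \cite[Lemma 1]{LM} with $x=6ML$. It shows that, outside an event of probability $p^{-M}\le\delta$,
\[
\|\Pi_s\epsilon\|^2\le\lambda\quad\text{whenever }|s|\le4M .
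\]
The events excluded so far have total probability at most $4\delta$. The rest of the argument is deterministic.

Since $\RSS(s)-\|\epsilon\|^2=\Delta(s)+2\epsilon^\top[I-H(s)]\mu-\|H(s)\epsilon\|^2$, every $s$ with $|s|\le4M$ satisfies
\[
\{\Delta(s)^{1/2}-\sqrt\lambda\}^2-2\lambda\ \le\ \RSS(s)-\|\epsilon\|^2\ \le\ \{\Delta(s)^{1/2}+\sqrt\lambda\}^2-\lambda .
\]
Hence $\RSS(s_*)\le\RSS(s^\circ)$ implies $\Delta(s_*)^{1/2}\le\Delta(s^\circ)^{1/2}+3\sqrt\lambda$. As $A/\delta\ge2$,
\[
\|H(s_*)y-\mu\|\le\Delta(s_*)^{1/2}+\sqrt\lambda\le\{(A/\delta)k^{3/2}+4\}\sqrt\lambda\le\sqrt\Lambda .
\]
This proves (i), and it also shows that $\Delta(s_*)\le\Lambda$.

Suppose now that $\Delta_{4M}>\Lambda$. Then $s_0\subset s_*$. For $j\in s_*$ let $H_j=H(s_*)-H(s_*\setminus\{j\})$. Deleting $j$ raises the $\RSS$ by $\|H_jy\|^2$, and $\|H_j\epsilon\|\le\sqrt\lambda$. If $j\notin s_0$, then $H_j\mu=0$, so $j\notin\hat s$. If $j\in s_0$, then
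\[
\|H_j\mu\|^2=\Delta(s_*\setminus\{j\})>\Lambda\ge4\lambda,
\]
so $j\in\hat s$. This proves (ii).

Finally, $kL\ge k+1\ge2$ and $m\le\log_2(kL)+1$ give $M\le(kL)^{8+6\log_2(4\Gamma)}$. Together with the definitions of $\Gamma$ and $\Lambda$, this yields (\ref{size}).
\end{proof}

We now let all quantities depend on $n$, except that $A$ is fixed, and we add the identifiability condition.
\begin{description}
\item[A3] For some $\rho\in(0,1)$, however small, $P(\Delta_{n^\rho}>\sigma^2n^\rho)\to1$.
\end{description}
This is the condition used for the extended BIC in \cite{LC2}, with $n^\rho$ in place of the model size of order $k$ and the separation of order $k\ln p$ that appear there.

\begin{theorem}\label{cons}
Suppose that A1--A3 hold.
\begin{enumerate}
\item[(a)] If $k\ln p=n^{o(1)}$, then $\eta$ and $\delta$ can be chosen so that $P(\hat s=s_0)\to1$ and the running time is $p^{2+o(k)}\,\mathrm{poly}(n,\ln R)$.
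\item[(b)] Fix $\eta$ and $\delta$. If $k\ln p=O(n^\kappa)$ with $\kappa<\rho\eta/\{C\ln(A/\delta)\}$, then $\liminf P(\hat s=s_0)\ge1-4\delta$ and the running time is $p^{2+\eta k}\,\mathrm{poly}(n,\ln R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (a), let $\zeta=\ln(kL)/\ln n\to0$, and take $\eta=\zeta^{1/3}$ and $\delta=\exp(-\zeta^{-1/3})$. In both parts, the right side of (\ref{size}) is eventually at most $n^\rho$. Since $\Delta_K$ is nonincreasing in $K$, A3 gives $P(\Delta_{4M}>\Lambda)\to1$. By Theorem \ref{main},
\begin{equation}\label{err}
P(\hat s\ne s_0)\le4\delta+P(\Delta_{4M}\le\Lambda),
\end{equation}
and both parts follow.
\end{proof}

\subsection{The case of random feature matrix}
\label{sec32}

Let the rows of $X$ be independent $N(0,\Sigma)$ vectors, independent of $(\beta,\epsilon)$. Here $\Sigma$ is any correlation matrix, possibly singular. From now on $\beta$ and the $\tau_j$ refer to the columns before rescaling. The residual variance of the signal given the features in $s$ is
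\[
\Psi(s)=\beta^\top(\Sigma-\Sigma_{Ss}\Sigma_{ss}^{+}\Sigma_{sS})\beta ,
\]
where $\Sigma_{ss}^+$ is the Moore--Penrose inverse. Assumptions A2 and A3 are replaced by their population versions.
\begin{description}
\item[A2$'$] $\sqrt{2n}\,\max_{j\in s_0}\tau_j\le R\sigma$.
\item[A3$'$] For some $\rho\in(0,1)$ with $n^\rho\ln p=o(n)$, with probability tending to $1$,
\[
\min\{\Psi(s):|s|\le n^\rho,\ s_0\not\subset s\}>4\sigma^2n^{\rho-1}.
\]
\end{description}

\begin{theorem}\label{rand}
Under A1, A2$\,'$ and A3$\,'$, the conclusions of Theorem \ref{cons} hold.
\end{theorem}

\begin{proof}
Since $\ln p=o(n)$, all columns satisfy $\|X_j\|^2\le2n$ with probability tending to $1$. On this event A2 holds, and (\ref{err}) applies conditionally on $X$. It remains to verify A3.

Let $|s|\le n^\rho\le n/2$. Given $\beta$ and $X(s)$, the variable $\Delta(s)$ is distributed as $\Psi(s)\chi^2_d$, with $d=n-\mathrm{rank}\,X(s)\ge n/2$. We have $P(\chi_d^2\le d/2)\le e^{-d/16}$ by \cite[Lemma 1]{LM}. Hence $\Delta(s)\ge n\Psi(s)/4$ for all these $s$, except with probability at most $(p+1)^{n^\rho}e^{-n/32}\to0$. Now A3$'$ gives A3.
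\end{proof}

\subsection{Special cases}
\label{sec33}

\noindent\textbf{Special case I: every matrix in general position.}
Let $\sigma_0=0$, and let the nonzero coefficients be independent and uniform on $[1,2]$. Suppose that $p\ge n\ge4M+k$ and that any $n$ columns of $X$ are linearly independent. Then $\Delta_{4M}$ is bounded below by a positive number that depends only on $X$. Since $M$ does not depend on $\sigma$, we may choose $\sigma$ so small that $\Lambda<\Delta_{4M}$. Theorem \ref{main} then gives $\hat s=s_0$ with probability at least $1-4\delta$, for every $s_0$.

The small value of $\sigma$ costs little time. Suppose that $X$ has integer entries of absolute value at most $2^b$. The squared distance of a column from the span of at most $n-1$ others is a ratio of positive integer Gram determinants. By Hadamard's inequality it is at least $(n4^b)^{-n}$, and so is $\Delta_{4M}$. It therefore suffices to take $\ln R=O(n(b+\ln n))$.

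For fixed $k$ and $\delta$, take $\eta=0.01/k$. Every such matrix with at least $(\ln p)^{O(k)}$ rows then allows exact recovery in $p^{2.01}\,\mathrm{poly}(n,b)$ operations.

\medskip
\noindent\textbf{Special case II: small sparse eigenvalues.}
Let $\phi$ be the smallest eigenvalue of $n^{-1}X(s)^\top X(s)$ over $|s|\le n^\rho+k$. Then $\Delta_{n^\rho}\ge n\phi\min_{j\in s_0}\beta_j^2$. So A3 holds if, with probability tending to $1$,
\[
\phi\,\min_{j\in s_0}\beta_j^2>\sigma^2n^{\rho-1}.
\]
With coefficients and noise of order one, $\phi$ may vanish almost as fast as $1/n$. With a stronger signal it may vanish faster still.

\medskip
\noindent\textbf{Special case III: a design on which the sequential Lasso fails.}
Let $s_0=\{1,2\}$, let $\beta_1,\beta_2$ be independent and uniform on $[1,2]$, and let $\sigma$ be fixed. Let $x_1,x_2,u_3,\dots,u_p$ be independent standard normal variables. The features are $x_1$, $x_2$ and
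\[
x_l=a\,(x_1+x_2)/\sqrt2+\sqrt{1-a^2}\,u_l\quad(l\ge3),\qquad a=0.95 .
\]
The covariance of $x_3$ with the response is $a(\beta_1+\beta_2)/\sqrt2\ge1.007\max(\beta_1,\beta_2)$. With probability tending to $1$, the sequential Lasso therefore begins with an irrelevant feature, which it never removes.

On the other hand, suppose that $s$ omits $j\in\{1,2\}$. Conditioning also on the other relevant feature gives
\[
\Psi(s)\ge\beta_j^2\Big\{1+\frac{a^2|s|}{2(1-a^2)}\Big\}^{-1}\ge\frac1{1+5|s|}.
\]
Hence A3$'$ holds for every $\rho<1/2$ with $n^\rho\ln p=o(n)$, and Theorem \ref{rand} applies.

\subsection{Limits of the result}
\label{sec34}

Theorem \ref{main} does not cover every coefficient vector, and the exceptional set depends on $X$ and $s_0$. It therefore does not settle the questions raised in \cite{KKMR,CMS} about adversarial coefficients.

The exponent in (\ref{size}) is of order $k$ when the exponent of the running time is held fixed. It also grows like $\ln(1/\delta)$, which is why Theorem \ref{cons}(b) gives a prescribed confidence level rather than a probability tending to $1$. We do not know whether a sample size linear in $\ln p$ is attainable at a comparable cost. Finally, the constants in (\ref{constants}) are far too large for practical use, and we make no claim about numerical performance.

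\end{document}
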